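# Finiteness and hyperbolicity of physical and maximal entropy measures for typical partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider all partially hyperbolic diffeomorphisms with one-dimensional center on a closed manifold. We find a $C^1$-open and dense set in which every $C^2$ diffeomorphism has two properties. It has finitely many physical measures, all hyperbolic, whose basins cover almost every point. Its ergodic measures of high entropy have center exponent bounded away from zero, and it has finitely many ergodic measures of maximal entropy, each exponentially mixing up to a period. No center foliation, accessibility or transitivity is assumed.

## 1. Introduction

Let $M$ be a closed manifold of dimension $d$. Let $\mathrm{PH}$ be the open set of $C^1$ diffeomorphisms with a dominated splitting $E^s\oplus E^c\oplus E^u$ into nonzero bundles, where $E^s$ is contracted, $E^u$ is expanded and $\dim E^c=1$. For an invariant probability $\mu$, put $\lambda^c(\mu)=\int\log\|Df|E^c\|\,d\mu$. A *Gibbs $u$-state* is an invariant probability with absolutely continuous conditional measures on strong unstable leaves.

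Tahzibi and Yang [TY] discuss the problem of whether the natural measures of typical partially hyperbolic systems are hyperbolic, and recall Buzzi's questions for one-dimensional center. For physical measures, the problem is tied to Palis's conjecture [P] that, densely, finitely many physical measures describe almost every orbit. We treat both kinds of measures, in all of $\mathrm{PH}$.

**Theorem A.** *Every $f$ in a $C^1$-open and dense subset of $\mathrm{PH}$ has a $C^1$-neighborhood $\mathcal U$ and a constant $c>0$ such that, for every $C^2$ map $g\in\mathcal U$:*

1. *every ergodic Gibbs $u$-state satisfies $|\lambda^c|\ge c$;*
2. *$g$ has finitely many physical measures. They are ergodic hyperbolic SRB measures, and their basins cover Lebesgue almost all of $M$.*

**Theorem B.** *Every $f$ in a $C^1$-open and dense subset of $\mathrm{PH}$ has a $C^1$-neighborhood $\mathcal U$ and a constant $c>0$ such that, for every $C^2$ map $g\in\mathcal U$:*

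1. *every ergodic measure with entropy larger than $h_{\rm top}(g)-c$ satisfies $|\lambda^c|\ge c$;*
2. *$g$ is strongly positively recurrent in the sense of [BCS]. Hence it has finitely many ergodic measures of maximal entropy, each exponentially mixing for Hölder observables up to a period.*

**Corollary C.** *Any open set of transitive maps in $\mathrm{PH}$ has an open and dense subset in which each $C^2$ map is mostly contracting or mostly expanding. That is, the center exponents of its Gibbs $u$-states are all negative or all positive.*

Density is proved in the $C^1$ topology only.

### Previous results

*Physical measures.* Finiteness and basin covering were known under hypotheses on the exponents. These include mostly contracting center [BV], mostly expanding center [ABV], and hyperbolicity of all ergodic Gibbs $u$-states or SRB measures [HYY, CYZ, Bu, CM]. Theorem A shows that the last hypothesis holds open and densely.

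Results for typical maps were known in special classes, such as circle bundles [VY] and surface endomorphisms [T]. In all of $\mathrm{PH}$, there are open and dense results of a topological nature, such as finiteness of quasi-attractors [CPS]. See also [RT], which announces work on Gibbs $u$-states in dimension three.

*Maximal entropy.* For accessible maps with compact center leaves, finiteness is due to [HHTU], and the entropy gap outside the rotation type case is due to [TY]. In that class, density holds in the $C^\infty$ topology. Other results concern maps homotopic to Anosov [U], maps modeled on Anosov flows [BFT, CP], and maps satisfying an a priori entropy inequality [MP, EC]. Theorem B needs none of these assumptions.

### Method

The entropy form of the invariance principle in [TY] uses a center foliation and its quotient. We use instead a single diffeomorphism, chosen at random, that oscillates at a tiny scale $\rho$. During times of order $\log(1/\rho)$, most orbits of an unstable leaf meet independent parts of the perturbation. It therefore acts like noise, on all leaves simultaneously.

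For Theorem A, this noise raises center exponents by the mechanism of Shub and Wilkinson [SW], and produces SRB measures as in the zero-noise limits of [CY]. For Theorem B, it prevents any measure from having nearly maximal entropy along both strong foliations.

## 2. Conventions and known facts

We work in a small open set $\mathcal N\subset\mathrm{PH}$, with an adapted metric [G] making the three bundles almost orthogonal. Put $d_u=\dim E^u$. There are constants $1<\sigma<\Lambda$ and $\varepsilon_0>0$, and fixed narrow cone fields around $E^u$ and $E^{cu}$, such that every $f\in\mathcal N$ has the following properties.

- $\|Df^{\pm1}\|\le\Lambda$, and the conorm of $Df|E^u$ is pointwise at least $\sigma\max(1,\|Df|E^{cs}\|)$.
- Both cones are strictly invariant, and vectors in the $u$-cone are expanded by $\sigma$.
- The cones are also invariant for *chords* $\exp_x^{-1}x'$ with $d(x,x')\le\varepsilon_0$.

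We assume the same for inverses. The letter $C$ denotes constants depending only on $\mathcal N$.

A *lamination* is a nonempty compact invariant union of strong unstable leaves. Every lamination contains a minimal one. If $f_n\to f$ in $C^1$, Hausdorff limits of $f_n$-laminations are $f$-laminations.

Write $h$ for metric entropy, $h^u$ and $h^s$ for the entropies along the strong foliations, and $\lambda^u(\mu)=\int\log|\det Df|E^u|\,d\mu$. We use the following facts.

**(F1)** The functions $h,h^u,h^s$ are upper semicontinuous in $(f,\mu)$ for the $C^1\times$ weak-$*$ topology, and are averages over ergodic components. Moreover $h^u,h^s\le h$. In particular, $h_{\rm top}$ is upper semicontinuous and is attained by an ergodic measure [LVY, Y, HHW].

**(F2)** If $f$ is $C^2$ and $\mu$ is ergodic, then [LY]
$$h\le h^u+\max(\lambda^c,0),\qquad h\le h^s+\max(-\lambda^c,0).$$
If $\lambda^c>0$, then $h\le\lambda^u+\lambda^c$. In case of equality $\mu$ is SRB, and its support contains the Pesin unstable manifold of almost every point.

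**(F3)** The set $G(f)=\{\mu:h^u(\mu)=\lambda^u(\mu)\}$ is nonempty, compact and convex. It contains almost all ergodic components of its elements, and varies upper semicontinuously with $f\in\mathrm{PH}$ [HYY, CYZ, Y]. If $f$ is $C^2$, it is the set of Gibbs $u$-states. In that case their supports are laminations, and every lamination carries one [BDV, §11.2].

**(F4)** If $f$ is $C^2$ and $\mu$ is ergodic with $\lambda^c\ne0$, there are horseshoes with entropy arbitrarily close to $h(\mu)$. If $\lambda^c<0$, there is a periodic point with contracting center whose stable manifold meets the strong unstable leaf of a point of $\operatorname{supp}\mu$ [K].

**(F5)** Given $f\in\mathrm{PH}$ and $c>0$, there is $r>0$ such that, for maps near $f$, every ergodic measure with $\lambda^c\le-c$ gives mass at least $r$ to points having a stable disk of radius $r$ tangent to $E^{cs}$. The symmetric statement holds when $\lambda^c\ge c$. This is the usual consequence of Pliss's lemma [ABV].

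**(F6)** If $f\in\mathrm{PH}$ is $C^2$ and no ergodic Gibbs $u$-state has $\lambda^c=0$, then conclusion 2 of Theorem A holds for $f$ ([CM, Theorem A]; see also [HYY, CYZ, Bu]).

## 3. The random perturbation

Fix a smooth $f\in\mathcal N$, a smooth function $a:M\to[0,1]$, and a small $\delta>0$. Here *small* means that $\delta$ is below a threshold depending only on $\mathcal N$, and that the $C\delta$-neighborhood of $f$ lies in $\mathcal N$. Bundles are those of $f$. We let $\rho\to0$, and $o(1)$ refers to this limit. Put
$$R=\rho^{1/3},\qquad L=\log(1/\rho),\qquad n_0=\lceil 2L/\log\sigma\rceil .$$

Take a maximal $R$-separated set $\{z_b\}$. Choose smooth functions $\beta_b\ge0$ supported in $B_b=B(z_b,2R)$, with $\sum\beta_b^2=1$ and $\|D^k\beta_b\|\le C_kR^{-k}$. Each point lies in at most $C$ of these balls.

In the exponential chart at $z_b$, choose unit vectors $e_b^u\in E^u(z_b)$ and $e_b^c\in E^c(z_b)$, and a linear form $\ell_b$ of norm at most $C$ with $\ell_b(e_b^u)=\ell_b(e_b^c)=1$. We use two choices of constant vector fields:
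$$v_b=e_b^u-e_b^c\quad\text{(type I)},\qquad v_b=e_b^c\quad\text{(type II)}.$$
Given phases $\theta=(\theta_b)$, set $\varphi_b(y)=\ell_b(y)/\rho+\theta_b$ and
$$\Phi_\theta(y)=\exp_y\Big(\delta\rho\,a(y)\sum_b\beta_b(y)\sin\varphi_b(y)\,v_b\Big),\qquad g_\theta=\Phi_\theta\circ f. \tag{1}$$
Then
$$D\Phi_\theta=I+B+o(1),\qquad B=\delta a\sum_b\beta_b\cos\varphi_b\;v_b\otimes\ell_b. \tag{2}$$
So $g_\theta$ is a diffeomorphism, $C\delta$-close to $f$ in $C^1$ and $C\delta\rho$-close in $C^0$. It preserves cones of width $C\delta$ around $E^u$ and $E^{cu}$.

If the metric is rescaled by $1/\rho$, the maps $g_\theta^{\pm1}$ have derivatives of each order bounded uniformly in $\rho$ and $\theta$. By the unstable manifold theorem, so do their local strong unstable leaves.

A *small disk* is a ball $D$ of radius $\rho^2$ in a strong unstable leaf of some $g_{\theta'}$. We parametrize it by the unit ball, using the exponential map of the leaf. Let $m_D$ be normalized Lebesgue measure in this parametrization, and $2D$ the ball of twice the radius. For every $\theta$ and $n\ge0$, the disk $g_\theta^n(2D)$ is tangent to the $C\delta$-cone around $E^u$ and has curvature at most $C/\rho$.

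**Lemma 1.** *For each $k$ there is a family $\mathcal D_k$ of at most $\rho^{-C_k}$ small disks such that every small disk is $\rho^k$-close, as a parametrized disk, to one of them.*

*Proof.* The $j$-th derivatives of the parametrizations are $O(\rho^{j+1})$. So a parametrization is determined up to $O(\rho^{k+2})$ by its Taylor polynomial of degree $k$. Discretize the coefficients, and choose one disk in each nonempty class. ∎

**Lemma 2.** *Let $D$ be a small disk, $g=g_\theta$, $n\ge n_0$, $0\le n'<n$ and $z\in M$. Each of the sets*
$$\{x:d(g^nx,z)\le4\Lambda R\},\qquad\{x:d(g^nx,g^{n'}x)\le4\Lambda R\}$$
*has $m_D$-measure at most $\rho^{1/10}$.*

*Proof.* Since $\sigma^n\rho^2\ge1$, we can cover $g^nD$ with bounded multiplicity by intrinsic balls $\Delta\subset g^n(2D)$ of radius $\rho^{1/6}$. On $g^{-i}\Delta$, the logarithm of the Jacobian of $g$ along the disk oscillates by at most $C\min(\delta,\sigma^{-i}/\rho)$. Summing over $i$, the distortion of $g^{-n}|\Delta$ is at most $C\rho^{-C\delta}$.

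The image under $g^n$ of either set meets $\Delta$ in a set of diameter at most $CR$. For the second set, this holds because $g^{n'-n}|\Delta$ contracts ambient distances by a factor $\sigma^{-1/2}$. The measure is therefore at most $C\rho^{-C\delta}R/\rho^{1/6}\le\rho^{1/10}$. ∎

## 4. Gibbs $u$-states of the perturbation

**Proposition 3.** *Let $f,a,\delta$ be as in §3. There are smooth diffeomorphisms $g_j$, which are $C\delta$-close to $f$ in $C^1$, converge uniformly to $f$, and equal $f$ on $f^{-1}\{a=0\}$, with the following property. If $\nu_j\in G(g_j)$, then every accumulation point $(\mu,t)$ of $(\nu_j,\lambda^c(\nu_j))$ satisfies:*

1. *$\mu\in G(f)$;*
2. *$t\ge\lambda^c(\mu)+\frac{\delta^2}5\int a^2d\mu$;*
3. *if $a\equiv1$, then $h(\mu)\ge\lambda^u(\mu)+\lambda^c(\mu)$.*

We use type I, with independent phases uniformly distributed on the circle. Let $\mathcal K$ be the set of pairs $(\mu,t)$ satisfying 1–3. It is closed and convex. We use the Wasserstein distance on measures, so distance to $\mathcal K$ is a convex function.

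Let $N=\lceil AL\rceil$, where $A$ is a large constant. For an orbit $y_0,\dots,y_N$ of a sequence of maps of the form (1), define
$$\Xi=\Big(\frac1N\sum_{n<N}\delta_{y_n},\ \frac1N\log s\Big),$$
where $s$ is the $(d_u+1)$-th largest singular value of the derivative of the composition. We first treat noise that is independent in time.

**Lemma 4.** *Fix $\theta$ and a small disk $D$. Choose $x$ with law $m_D$, and put $y_0=g_\theta^{n_0}x$ and $y_{n+1}=g_{\theta^n}y_n$, with independent random $\theta^0,\theta^1,\dots$. Given $\varepsilon>0$, if $A$ is large and then $\rho$ is small,*
$$\mathbb P\big(\operatorname{dist}(\Xi,\mathcal K)>\varepsilon\big)\le\varepsilon$$
*uniformly in $\theta$ and $D$.*

*Proof.* By compactness, it suffices to show for each of the three conditions that $\Xi$ is close to satisfying it with probability close to one.

*Condition 2.* Let $P_n$ and $Q_n$ be the images at $y_n$ of $E^u(y_0)$ and $E^{cu}(y_0)$. By domination, $\log s$ is the log-Jacobian of the composition on $Q_0$, minus that on $P_0$, up to $O(1)$.

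Measure volumes on $P_n$ in $TM/E^{cs}$, and on $Q_n$ in $TM/E^s$. Then $Df$ multiplies each volume by a continuous function of the point alone. The logarithm $\psi$ of the ratio of these functions satisfies $\int\psi\,d\mu=\lambda^c(\mu)$ for $f$-invariant $\mu$.

Let $\pi$ be the projection onto $Df(P_n)$ along $E^{cs}$. By (2), the map $D\Phi_{\theta^n}$ adds
$$\operatorname{tr}(\pi B)-\tfrac12\operatorname{tr}\big((\pi B)^2\big)+O(\delta^3a^3)+o(1)$$
to the log-volume. Given the past, the $\varphi_b$ are independent and uniform. So the conditional mean of this term is
$$-\frac{\delta^2a^2}4\sum_b\beta_b^2\,\ell_b(\pi v_b)^2+O(\delta^3a^3)+o(1).$$
Here $\ell_b(\pi v_b)=\ell_b(e_b^u)+O(\delta)=1+O(\delta)$.

The same formula holds for $Q_n$, with the projection onto $Df(Q_n)$ along $E^s$. In that case $\ell_b(\pi v_b)=\ell_b(v_b)+O(\delta)=O(\delta)$.

The difference of the two log-volumes thus has increments with conditional mean at least $\psi(y_n)+\delta^2a(fy_n)^2/5-o(1)$. The increments are bounded, and Azuma's inequality gives the assertion.

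*Conditions 1 and 3* concern positions only. Define $f_\theta$ by replacing $\sin\varphi_b(y)$ with $\sin\theta_b$ in (1). For fixed $y$, the random points $f_\theta(y)$ and $g_\theta(y)$ have the same law. We may therefore assume $y_{n+1}=f_{\theta^n}y_n$. Since $\rho/R^2\to0$, the maps $f_\theta$ converge to $f$ in $C^2$, uniformly in $\theta$.

*Condition 1.* Fix all the $\theta^n$. The curvature of $g_\theta^{n_0}(2D)$ and the logarithmic gradient of the pushed-forward Lebesgue density are at most $C/\rho$. After $n_0$ further steps, both are bounded independently of $\rho$, and they remain so.

The Pesin–Sinai argument [BDV, §11.2] now applies. As $A\to\infty$ and $\rho\to0$, every limit of the expected empirical measures has absolutely continuous conditionals on the strong unstable leaves of $f$. If we condition on events with probability bounded below, the new limits are $f$-invariant and bounded by a multiple of such a measure. They therefore lie in $G(f)$.

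Suppose the empirical measure stayed away from $G(f)$ with probability bounded below. Along a subsequence it would lie, with probability bounded below, in a fixed closed ball disjoint from $G(f)$. Balls are convex, so this is a contradiction.

*Condition 3.* Let $a\equiv1$, and let $\mu$ be $f$-invariant with $\lambda^u(\mu)+\lambda^c(\mu)-h(\mu)=4\eta>0$. By compactness, it suffices to find a neighborhood $\mathcal V$ of $\mu$ in which the empirical measure is unlikely to lie.

Take a finite partition of diameter less than $\varepsilon_0$ with $\mu$-null boundary. Choose $q$ so that the entropy per symbol of its words of length $q$ is less than $h(\mu)+\eta$. If $\mathcal V$ and $\rho$ are small, orbits with empirical measure in $\mathcal V$ have $q$-word frequencies close to those of $\mu$. Counting words with given frequencies, they have at most $e^{N(h(\mu)+2\eta)}$ names.

Cover $g_\theta^{n_0}D$ by at most $\rho^{-C}$ subdisks $\Delta$ of radius $\rho$. For each, choose $b$ with $\beta_b\ge1/C$ on $f\Delta$, and fix all phases except $\theta_b^0$. As $y_0$ ranges over $\Delta$ and $\sin\theta^0_b$ over $[-1,1]$, the point $y_1$ describes a $(d_u+1)$-dimensional disk $\Sigma$. Its tangent spaces and chords lie in the $cu$-cone. Discard the event, of arbitrarily small fixed probability, that $|\sin\theta_b^0|$ is near $1$. The remaining law of $y_1$ has density at most $\rho^{-C}$ on $\Sigma$.

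Consider the points of $\Sigma$ with a given name and empirical measure in $\mathcal V$. Their images at time $N-1$ lie in one partition element and have all chords in the $cu$-cone. So these images lie in a Lipschitz graph of volume at most $C$. The Jacobian along $\Sigma$ at these points is at least $e^{N(\lambda^u(\mu)+\lambda^c(\mu)-\eta)}$, if $\mathcal V$ and $\rho$ are small.

Summing over names and subdisks gives probability at most $\rho^{-C}e^{-\eta N}$. This tends to zero once $A>C/\eta$. ∎

*Proof of Proposition 3.* Fix $\varepsilon$, and take $A>1/\varepsilon$ as in Lemma 4. Let $\Xi_\theta(x)$ be the value of $\Xi$ on the $g_\theta$-orbit starting at $g_\theta^{n_0}x$. Call $x$ *bad* if $\operatorname{dist}(\Xi_\theta(x),\mathcal K)>\varepsilon$.

Fix $D$. Choose $\theta$ at random and, independently, $J=N^2$ independent points $x^1,\dots,x^J$ with law $m_D$. Run their orbits for $n_0+N$ steps, one after another. An orbit at $x$ *reads* the phases $\theta_b$ with $f(x)\in B_b$. It *collides* if, at a time $n\ge n_0$, it reads a phase read earlier by itself or by a previous orbit.

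Condition on $x^1,\dots,x^{j-1}$ and the phases they read. The unread phases remain independent and uniform. By Lemma 2, applied for each fixed $\theta$, orbit $j$ collides with probability at most
$$J(n_0+N)^2\rho^{1/10}=o(1).$$
Until it collides, this orbit and its derivatives can be coupled exactly with the process of Lemma 4, because it reads only new phases from time $n_0$ on. So $x^j$ is bad with conditional probability at most $2\varepsilon$. It follows that
$$\mathbb E\big[m_D(\text{bad})^J\big]\le(2\varepsilon)^J,\qquad\mathbb P\big(m_D(\text{bad})>4\varepsilon\big)\le2^{-J}.$$

For fixed $k$ we have $2^{-J}\#\mathcal D_k\to0$. Hence some $\theta$ satisfies $m_D(\text{bad})\le4\varepsilon$ for all $D\in\mathcal D_k$.

Since $N=O(L)$ and $\|D^2g_\theta\|\le C/\rho$, the function $\Xi_\theta$ has Lipschitz constant at most a power of $1/\rho$ depending on $A$. Choosing $k$ large, we get
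$$m_D\{\operatorname{dist}(\Xi_\theta,\mathcal K)>2\varepsilon\}\le4\varepsilon\quad\text{for every small disk }D.$$

Let $\nu\in G(g_\theta)$. Its leafwise densities vary by a bounded factor on balls of radius $2\rho^2$. By Fubini's theorem on the leaves, $\nu\le C\int m_{D(x)}\,d\nu(x)$, where $D(x)$ is the small disk of $g_\theta$ centered at $x$. Thus $\int\operatorname{dist}(\Xi_\theta,\mathcal K)\,d\nu\le C\varepsilon$.

By invariance and domination, $\int\Xi_\theta\,d\nu=(\nu,\lambda^c(\nu)+O(1/N))$. By convexity, $(\nu,\lambda^c(\nu))$ is $C\varepsilon$-close to $\mathcal K$. Letting $\varepsilon\to0$ gives the sequence $g_j$. ∎

## 5. Proof of Theorem A and Corollary C

For a closed set $Z$, put
$$\alpha(g,Z)=\min\{\lambda^c(\mu):\mu\in G(g),\ \mu(Z)=1\},\qquad\min\emptyset=+\infty.$$
By (F3), an inequality $\alpha(g,Z)>c$ persists when $g$ is perturbed and $Z$ is slightly enlarged. Let $\mathcal Z$ be a countable family of closed sets containing arbitrarily small neighborhoods of every closed set.

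**Lemma 5.** *There is a residual set $\mathcal R\subset\mathcal N$ such that, for $g\in\mathcal R$:*

- **(R1)** *$G(\cdot)$ and the set of laminations vary continuously at $g$;*
- **(R2)** *the closure of the unstable manifold of each hyperbolic periodic orbit is Lyapunov stable;*
- **(R3)** *the support of each $\mu\in G(g)$ contains a lamination;*
- **(R4)** *$\alpha(g,Z)\neq0$ for every $Z\in\mathcal Z$.*

*Proof.* Semicontinuous maps are continuous on a residual set, which gives (R1). Property (R2) is a known consequence of the connecting lemma [CMP].

For $Z\in\mathcal Z$, the conditions "$Z$ contains no lamination" and "$\alpha(g,Z)=+\infty$" are open. For smooth maps, the first implies the second. So this implication fails only on a nowhere dense set. A closed set containing no lamination has a neighborhood containing none, and (R3) follows.

For (R4), let $g$ be a continuity point of $\alpha(\cdot,Z)$ with $\alpha(g,Z)=0$. Given a small $\delta$, take a smooth $f$ very close to $g$, so that $\alpha(f,Z)>-\delta^2/5$. Proposition 3 with $a\equiv1$ gives $\alpha(g_j,Z)>0$ for large $j$. Hence $g$ lies in the boundary of the open set $\{\alpha(\cdot,Z)>0\}$, which is nowhere dense. ∎

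Call a lamination $K$ *absorbing* if $\omega(x)\supset K$ implies $\omega(x)=K$. Lyapunov stable laminations are absorbing. If the support of an ergodic measure contains an absorbing lamination, the two are equal.

**Lemma 6.** *If $g\in\mathcal R$ and $K$ is a lamination with $\alpha(g,K)>0$, then $K$ is absorbing.*

*Proof.* Choose $c>0$ and a closed neighborhood $Z_0$ of $K$ such that $\alpha(\cdot,Z_0)>c$ near $g$. Let $Z\subset Z_0$ be any closed neighborhood of $K$. By (R1), all maps near $g$ have a lamination in $Z$.

Take a smooth $f$ near $g$, and apply Proposition 3 with $a\equiv1$. Choose $\delta$ so small that the $g_j$ also have laminations in $Z$. These carry Gibbs $u$-states. In the limit we obtain $\mu\in G(f)$ with $\mu(Z)=1$ and $h(\mu)\ge\lambda^u(\mu)+\lambda^c(\mu)$.

Almost every ergodic component of $\mu$ has $\lambda^c>c$, so by (F2) almost every one is SRB. By (F5), $Z$ contains a disk tangent to $E_f^{cu}$, with radius independent of $Z$ and $f$. Letting $Z\downarrow K$ and $f\to g$, we find a disk in $K$ tangent to $E^{cu}_g$.

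The strong stable leaves through this disk cover an open set $V$ meeting $K$. Every point of $V$ has its $\omega$-limit set in $K$. An orbit with $\omega(x)\supset K$ enters $V$, and the lemma follows. ∎

By (R1), if $g_n\to g\in\mathcal R$, every ergodic $\mu\in G(g)$ is a limit of measures in $G(g_n)$. These may be chosen ergodic. Indeed, $\mu$ is extremal, so their ergodic decompositions converge to the Dirac mass at $\mu$.

**Lemma 7.** *Let $g\in\mathcal R$. Let $\mu\in G(g)$ be ergodic, with $\lambda^c(\mu)<0$, and supported on a minimal lamination $K$. Suppose that $C^2$ maps $g_n$ converge to $g$ in $C^1$, and that ergodic $\nu_n\in G(g_n)$ converge to $\nu$ with $\nu(K)>0$. Then $\nu=\mu$.*

*Proof.* Take ergodic $\mu_n\in G(g_n)$ converging to $\mu$. By (F5), there is $r>0$ such that, for large $n$, the set $Y_n$ of points in the basin of $\mu_n$ with a stable disk of radius $r$ has $\mu_n(Y_n)\ge r$. So we can choose $x_n\in Y_n$ with $d(x_n,K)\to0$ that is a density point of $Y_n$ in its strong unstable leaf.

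Every Hausdorff limit of $\operatorname{supp}\nu_n$ is a lamination meeting $K$, hence containing $K$. So there are points $y_n$ with $d(x_n,y_n)\to0$ such that almost every point of $W^u_{\rm loc}(y_n)$ is in the basin of $\nu_n$.

For large $n$, the stable disks through points of $Y_n$ near $x_n$ cross $W^u_{\rm loc}(y_n)$. By absolute continuity of the Pesin stable lamination, the two basins intersect. Hence $\nu_n=\mu_n$. ∎

*Proof of Theorem A.* The set of maps having a neighborhood and a constant as in conclusion 1 is open. By (F6), it suffices to show that it is dense. Fix a smooth $f\in\mathcal N$ and a small $\delta$.

**Step 1: finitely many periodic orbits.** These play the role of the skeletons of [DVY]. Let $p$ be periodic with contracting center. Every strong unstable leaf passing near $p$ crosses $W^s_{\rm loc}(p)$, so every lamination passing near $p$ contains $p$. Thus the condition $p\in\operatorname{supp}\mu$ is open in $G(f)$.

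By (F4), every $\mu\in G(f)$ with $\lambda^c(\mu)\le-\delta^2/20$ has such a point in its support. By compactness, there is a finite union $F$ of periodic orbits with contracting center that meets all these supports.

Gibbs $u$-states have no atoms, and $G(f)$ is compact. So we can choose $a$ vanishing near $F$ with $\int a^2d\mu\ge1/2$ for all $\mu\in G(f)$. The maps $g_j$ of Proposition 3 equal $f$ on a fixed neighborhood of $F$. Hence there is an open set $U\supset F$, independent of $j$, such that every map $g$ sufficiently near one of the $g_j$ satisfies:

(a) every lamination meeting $U$ contains the continuation of an orbit of $F$.

Suppose $\nu_j\in G(g_j)$ and $\nu_j(U)=0$. Any accumulation point $(\mu,t)$ of $(\nu_j,\lambda^c(\nu_j))$ has $\mu\in G(f)$ and $\mu(U)=0$. Therefore $t\ge-\delta^2/20+\delta^2/10>0$. So for large $j$, every $g$ near $g_j$ also satisfies:

(b) $\alpha(g,M\setminus U)>0$.

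Fix $g\in\mathcal R$ satisfying (a) and (b) and $C\delta$-close to $f$.

**Step 2: the structure of $G(g)$.** A minimal lamination disjoint from $U$ is absorbing, by (b) and Lemma 6. By (a), a minimal lamination meeting $U$ is the closure of the unstable manifold of one of finitely many periodic orbits. Call these laminations $K_1,\dots,K_l$. They are absorbing by (R2). By (R3), the support of every ergodic $\mu\in G(g)$ is therefore a minimal lamination.

A small neighborhood $Z\in\mathcal Z$ of $K_i$ contains no other minimal lamination. Otherwise, other minimal laminations would converge to $K_i$. They would then pass near its periodic orbit, and so contain it. By (R4), we get $\alpha(g,K_i)=\alpha(g,Z)\ne0$.

**Step 3: nearby maps.** Suppose that $C^2$ maps $g_n\to g$ have ergodic Gibbs $u$-states $\nu_n$ with $\lambda^c(\nu_n)\to0$. Passing to a subsequence, $\nu_n\to\nu\in G(g)$ and $\lambda^c(\nu)=0$.

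If $\nu$ charges some $K_i$ with $\alpha(g,K_i)<0$, Lemma 7 gives $\lambda^c(\nu)<0$. Otherwise, almost every ergodic component of $\nu$ has positive center exponent, by Step 2 and (b). Both cases are contradictions. So $g$ has a neighborhood and a constant as required. ∎

*Proof of Corollary C.* If the map $g$ above is transitive, its only absorbing lamination is $M$. So $M$ is minimal, and $\alpha(g,M)\ne0$ by (R4). If $\alpha(g,M)<0$, Lemma 7 and the remark preceding it show that $G(g)$ is a single measure. In either case $\lambda^c$ has one strict sign on $G(g)$. This is an open condition by (F3). ∎

## 6. Stable and unstable entropy cannot both be large

**Proposition 8.** *Let $f\in\mathcal N$ be smooth and $\delta$ small. There is $c>0$, depending only on $\mathcal N$ and $\delta$, with the following property. Arbitrarily $C^0$-close to $f$, there is a smooth $g$, $C\delta$-close to $f$ in $C^1$, such that*
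$$\min\big(h^u(\nu),h^s(\nu)\big)\le h_{\rm top}(f)-c$$
*for every ergodic measure $\nu$ of $g$.*

*Proof.* Use type II with $a\equiv1$, and independent phases uniform in $\{0,\frac\pi2,\pi,\frac{3\pi}2\}$. Put $h_*=h_{\rm top}(f)$. By (F3), $h_*\ge\log\sigma$.

**Step 1: an observable that detects the direction of time.** Let $T_\theta=\sum_b\beta_b\cos\varphi_b$. For fixed $y$ we have $\mathbb E\,T_\theta(y)=0$. On the other hand,
$$\varphi_b(\Phi_\theta y)=\varphi_b(y)+\delta\sum_{b'}\beta_{b'}(y)\sin\varphi_{b'}(y)\,\ell_b(v_{b'})+o(1).$$
Expanding the cosine and using $\ell_b(v_b)=1$ gives
$$\mathbb E\,T_\theta(\Phi_\theta y)=-\delta/2+O(\delta^2)+o(1).$$
Set
$$\Psi^+_\theta=T_\theta\circ g_\theta+\delta/5,\qquad\Psi_\theta^-=-T_\theta-\delta/5.$$
Every $g_\theta$-invariant $\nu$ has $\int\Psi_\theta^+d\nu+\int\Psi_\theta^-d\nu=0$, so one of the two integrals is nonnegative.

The pair $(g_\theta,\Psi_\theta)=(g_\theta,\Psi^+_\theta)$ has three properties.

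- **(P1)** On $B(y,\rho)$, both $g_\theta$ and $\Psi_\theta$ depend only on the phases in an index set $I(y)$. The sets $I(y)$ and $I(y')$ are disjoint when $d(y,y')>CR$.
- **(P2)** The chord from $f(x)$ to $g_\theta(x)$ has length at most $\rho$ and is $o(\rho)$-close to $E^c$.
- **(P3)** $|\Psi_\theta|\le C$, $\operatorname{Lip}\Psi_\theta\le C/\rho$, and $\mathbb E\,\Psi_\theta(y)\le-\delta/5$ for each $y$.

The pair $(g_\theta^{-1},\Psi^-_\theta)$ has the same properties relative to $f^{-1}$, and Lemma 1 also holds for stable disks. It therefore suffices to prove, from these properties:

$(*)$ *With probability tending to one, every ergodic $\nu$ with $\int\Psi_\theta\,d\nu\ge0$ has $h^u(\nu)\le h_*-c$.*

**Step 2: tubes.** Let $\kappa$ be a sufficiently small multiple of $\delta$. We then choose, in order, a small $\eta$, a small $\varepsilon\ll\varepsilon_0/\Lambda$, an integer $m$, a large $A$, and finally $\rho$.

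Choose $m$ so that $f$ has an $(m,\varepsilon)$-spanning set with at most $e^{m(h_*+\eta)}$ elements. Call the corresponding orbit segments *blocks*. For small $\rho$, each $g_\theta$-segment of length $m$ is $2\varepsilon$-close to a block.

Let $N\sim AL$ be a multiple of $m$, and $J=N^2$. A *position* is a pair $(j,n)$ with $1\le j\le J$ and $0\le n<N$. We order positions lexicographically, and call $(j,n)$ *active* if $n<N-n_0$.

A *tube* assigns a point of $M$ to each position. A tuple $(x^1,\dots,x^J)$ has the point $g_\theta^nx^j$ at position $(j,n)$. Every tuple follows, within $2\varepsilon$, a tube from the family $\mathcal W$ of concatenations of blocks, and
$$\#\mathcal W\le e^{JN(h_*+\eta)}.$$
Call a tuple *biased* if the average of $\Psi_\theta$ over its $JN$ points is at least $-\delta/10$.

**Claim.** *There is $c_1=c_1(\mathcal N,\delta)>0$ such that, for each fixed $k$, the following holds with probability tending to one. For every $D\in\mathcal D_k$, there is a family of at most $e^{JN(h_*+\eta-c_1)}$ tubes such that each biased tuple in $D^J$ follows one of them within $3\varepsilon$.*

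An active position is a *repeat* if its point is within $R^{3/4}$ of the point at an earlier active position. A tuple is *repetitive* if it has at least $\kappa JN$ repeats. Steps 3 to 5 prove the Claim.

**Step 3: repetitive tuples.** We use a Lempel–Ziv type compression. Put $l=\lfloor\log(1/R)/(4\log\Lambda)\rfloor<n_0$. Greedily choose disjoint windows of $l$ consecutive positions that start at repeats and cover all repeats. Each window stays $R^{1/2}$-close to a window starting earlier.

Record the starting positions of all these pairs of windows. Since $l\gg\log(JN)$, there are $e^{o(JN)}$ possibilities. The remaining positions form at most $JN/l+J$ intervals, of total length at most $(1-\kappa)JN$. Record blocks approximating them.

Following the pointers backwards recovers every point within $2\varepsilon+JNR^{1/2}<3\varepsilon$. So repetitive tuples need at most
$$\exp\big(JN[(1-\kappa)(h_*+\eta)+o(1)]\big)\tag{3}$$
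tubes.

**Step 4: an orbit in a given tube can be predicted.** Fix $D$ and $w\in\mathcal W$. A *candidate* consists of phases $\theta'$ and a tuple in $D^J$ whose $g_{\theta'}$-orbits follow $w$ within $2\varepsilon$.

We reveal $\theta$ by going through the active positions in order. At each one, choose by a fixed rule a candidate agreeing with the phases revealed so far, and stop if there is none. Its point $y$ at this position is the *prediction*. Then reveal the phases in $I(y)$.

We show by induction that every candidate agreeing with the previously revealed phases has its point within $\kappa\rho$ of $y$.

Let the position be $(j,n)$, and let $(x_i)$ and $(x_i')$ be the $j$-th orbits of two such candidates. For $i<n$, both points are within $\kappa\rho$ of the prediction at $(j,i)$. There the two maps coincide, by (P1). The initial chord lies in the $u$-cone, hence so does the chord at time $n$.

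Let $u_i$ and $c_i$ be the norms of the $E^u$ and $E^{cs}$ components of the chord at time $i$. Fix $C_0$ with $1+4/C_0\le\sigma^{1/2}$, and put $z_i=c_i+C_0\rho$. The orbits remain $4\varepsilon$-close. If $a_i\ge\sigma$ denotes the conorm of $Df|E^u(x_i)$, then (P2) gives
$$u_{i+1}\ge a_iu_i-\epsilon'(u_i+z_i),\qquad z_{i+1}\le\sigma^{-1/2}a_iz_i+\epsilon'(u_i+z_i),$$
where $\epsilon'\to0$ as $\varepsilon,\rho\to0$.

Suppose $d(x_n,x_n')>\kappa\rho$. Then $u_n\ge\kappa\rho/2$ and $z_n\le(1+2C_0/\kappa)u_n$. For small $\epsilon'$, this last inequality persists at all later times, and $u_{i+1}\ge\sigma^{3/4}u_i$. Thus $u_{n+n_0}\ge\kappa\rho^{-1/2}/2$, which is absurd. This completes the induction.

**Step 5: non-repetitive tuples.** Call a step *fresh* if no phase in $I(y)$ was revealed before. By (P3), the sum $S$ of $\Psi_\theta(y)+\delta/5$ over fresh steps is the final value of a supermartingale with bounded increments.

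Suppose that, for the true $\theta$, a biased non-repetitive tuple in $D^J$ follows $w$ within $2\varepsilon$. Then the procedure never stops, and the predictions are $\kappa\rho$-accurate. By (P1), every step that is not fresh is a repeat. Hence
$$S\ge JN\big(\delta/10-C\kappa-Cn_0/N\big)\ge JN\delta/20 .$$
By Azuma's inequality, this has probability at most $e^{-JN\delta^2/C}$.

The expected number of such $w$ is therefore at most $e^{JN(h_*+\eta-\delta^2/C)}$. Since $\#\mathcal D_k=e^{o(JN)}$, Markov's inequality and (3) prove the Claim, with $c_1=\frac13\min(\delta^2/C,\kappa\log\sigma)$.

**Step 6: entropy.** Fix $k$ large compared with $A$, and $g=g_\theta$ as in the Claim. Let $\nu$ be ergodic with $\int\Psi_\theta\,d\nu\ge0$.

Take a partition $\mathcal P$ of diameter at most $\rho^2/10$, with $\nu$-null boundary and $\log\#\mathcal P\le CL$. Let $\xi(x)=\mathcal P(x)\cap W^u_{\rm loc}(x)$. We have
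$$H_\nu(g^{-n}\xi\mid\xi)\ge n\,h^u(\nu)\qquad(n\ge1).\tag{4}$$
Indeed, the chain rule gives
$$H_\nu\Big(\bigvee_{i=1}^qg^{-in}\xi\ \Big|\ \xi\Big)\le q\,H_\nu(g^{-n}\xi\mid\xi).$$
The atoms of this join lie in unstable Bowen balls of length $qn$. The conditional measures of such balls decay almost everywhere at exponential rate $h^u(\nu)$ [LY, HHW]. Fatou's lemma gives (4).

Choose an atom of $\xi$ according to $\nu$, and then $J$ independent points $x^j$ according to its conditional measure. The average of $\Psi_\theta$ over this tuple is bounded by $C$ and has nonnegative mean. So it is at least $-\delta/20$ with probability at least $p=\delta/C$.

The atom lies in a small disk. Move the tuple to the nearby disk of $\mathcal D_k$. Since $k$ is large, its points move by at most $\rho^2$ at all positions. So the moved tuple is biased with probability at least $p$.

Encode the moved tuple by one bit, saying whether it is biased, and by a tube. Take the tube from the Claim if it is biased, and from $\mathcal W$ otherwise.

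Two points of one atom whose orbits remain $8\varepsilon$-close remain in the same local unstable leaf. So the atom, the tube and the elements $\mathcal P(g^{N-1}x^j)$ determine all the atoms $\xi(g^{N-1}x^j)$. By conditional independence and (4),
$$J(N-1)\,h^u(\nu)\le\log2+JN(h_*+\eta-pc_1)+CJL.$$
Taking $\eta=pc_1/4$ and $A$ large proves $(*)$, with $c=pc_1/2$. ∎

## 7. Making the entropy persistent

To use Proposition 8, we must prevent the topological entropy from dropping. We adapt the idea of Mañé's ergodic closing lemma [Ma], closing exponentially many orbits at once.

We use Pugh's perturbation lemma in the following form ([Cr, Théorème 2.5], [BC, Appendix A]). Given a $C^1$-neighborhood of $f$, a number $\kappa>0$ and a nonperiodic point, there are an integer $P$ and a chart at that point with this property. For every small cube $Q$ of the chart near that point and all $x,y\in Q$, there is $g$ in the neighborhood with $g^Px=f^Py$. Moreover, writing $Q'=(1+\kappa)Q$, we have $g=f$ outside $\bigcup_{0\le i<P}f^iQ'$, and $g^ix\in f^iQ'$ for $0\le i<P$.

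**Proposition 9.** *Let $f\in\mathcal N$ and $\eta>0$. Arbitrarily $C^1$-close to $f$, there is a smooth $f_1$ such that every $\tilde g\in\mathcal N$ sufficiently $C^0$-close to $f_1$ has $h_{\rm top}(\tilde g)\ge h_{\rm top}(f)-\eta$.*

*Proof.* It suffices to find a $C^1$ map $f_1$, since the conclusion passes to close approximations. Let $\mu$ be ergodic with $h(\mu)=h_*=h_{\rm top}(f)>0$. Inverting if necessary, assume $\lambda^c(\mu)\le0$.

Fix a small $\delta$. Take $\gamma\in(0,1/2)$ with $20d\gamma\log\Lambda<\eta/4$, and $0<\varepsilon\ll\gamma\delta$. Take $\kappa>0$ with $(1+2\kappa)^{d+1}<1.1$.

**Step 1: many returns.** There are a set $\Gamma$ of positive measure and constants $b>0$ and $\varepsilon_1\in(0,\varepsilon_0)$ such that, uniformly for $x\in\Gamma$, large $n$ and small $r$:

- (i) the Bowen ball $B_n(x,\varepsilon_1)$ has measure at most $e^{-n(h_*-\eta/4)}$;
- (ii) $\|Df^{j-i}|E^c(f^ix)\|\le e^{\varepsilon n}$ for $0\le i\le j\le n$;
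- (iii) the first return time of $x$ to $B(x,r)$ is at least $r^{-b}$.

These follow from Egorov's theorem together with, respectively, the Brin–Katok formula, Birkhoff's theorem, and the fact that return times to Bowen balls grow at the rate of the entropy [DW].

Apply Pugh's lemma at a nonperiodic point of $\operatorname{supp}(\mu|\Gamma)$. Consider cubes $Q$ of radius $r$ centered at a nearby typical point of $\Gamma$, and put $Q''=(1+2\kappa)Q$. For all small $r$,
$$\mu(Q)\ge r^{d+1},\qquad\mu(\Gamma\cap Q)\ge0.9\,\mu(Q).$$
The first inequality and the choice of $\kappa$ give arbitrarily small $r$ with $\mu(Q'')\le1.1\,\mu(Q)$.

The first return map to $Q''$ preserves $\mu|Q''$. So the points of $\Gamma\cap Q$ whose first return to $Q''$ lands in $Q$ have measure at least $0.8\,\mu(Q)$. For some $T$, those with return time $T$ have measure at least $r^{d+1}/(3T^2)$. By (iii), $T\to\infty$ and $r=e^{-o(T)}$ as $r\to0$.

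Put $m=\lfloor\gamma T\rfloor$. Sort these points by their locations at times $0$ and $T$, with precision $\Lambda^{-10m}$. By (i), one class contains a $(T,\varepsilon_1)$-separated set $x_1,\dots,x_J$ with $J\ge e^{T(h_*-\eta)}$.

**Step 2: closing and contracting.** Take $g$ from Pugh's lemma with $g^P(f^Tx_1)=f^Px_1$. The $i$-th *segment* is the sequence of $T$ points
$$f^Px_i,\dots,f^{T-1}x_i,\quad f^Tx_1,\ g(f^Tx_1),\dots,g^{P-1}(f^Tx_1).$$

Since $x_i\in Q$ and $f^kx_i\notin Q''$ for $0<k<T$, the following hold for large $T$.

- For $P\le k<T$, the point $f^kx_i$ is at distance at least $\Lambda^{-2m}$ from $\bigcup_{0\le j<P}f^jQ'$.
- For $0\le k\le P+m$ and $0\le k'<T$ with $k'\ne k$, we have $d(f^kx_i,f^{k'}x_i)\ge\Lambda^{-2m}$.

Put $s=\Lambda^{-3m}$ and $\tau=\Lambda^{-8m}$. The balls $B(f^kx_1,s)$, for $P<k\le P+m$, are disjoint. Each segment comes within $\tau$ of the center of each ball once, and otherwise stays at distance much larger than $s$ from it.

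Let $\psi$ be a diffeomorphism supported in these balls and $C\delta$-close to the identity in $C^1$. Choose it to be the homothety of ratio $1-\delta$, in exponential coordinates, on the concentric balls of radius $s/2$. Set $f_1=\psi\circ g$.

Any concatenation $(p_k)$ of segments is a $C\tau$-pseudo-orbit of $f_1$. On $B(p_k,s/(4\Lambda))$, the map $f_1$ equals $f$, with two exceptions in each segment. At $m$ steps it is $f$ followed by the homothety, and at $P$ steps it is $g$.

**Step 3: shadowing.** Let $\tilde g\in\mathcal N$ be $\tau$-close to $f_1$ in $C^0$. We construct disks $\Delta_k$ of radius $\varepsilon_1/10$, tangent to the $u$-cone and centered at points $\exp_{p_k}v_k$ with $v_k\in E^{cs}_f(p_k)$. Start with $v_0=0$. Take $\Delta_{k+1}\subset\tilde g\Delta_k$ centered at the local intersection with $\exp_{p_{k+1}}E_f^{cs}$.

Use the norm $\max(|v^s|,|v^c|)$ on $E_f^{cs}$. This bundle is $Df$-invariant and uniformly transverse to the $u$-cone. So, as long as $|v_k|\ll s$,
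$$|v_{k+1}|\le a_k|v_k|+C\tau .$$
Here $a_k=e^\varepsilon\|Df|E^c(p_k)\|$ at ordinary steps, with an extra factor $1-\delta$ at the homothety steps, and $a_k=C$ at the closing steps.

By (ii), the product of the $a_k$ over a segment is at most $C^Pe^{2\varepsilon T}(1-\delta)^m<1/2$. Over any subinterval of a segment it is at most $e^{3\varepsilon T}$. By induction, $|v_k|\le CTe^{6\varepsilon T}\tau\ll s$ for all $k$, so the construction never stops.

A point of $\bigcap_k\tilde g^{-k}\Delta_k$ shadows $(p_k)$ within $\varepsilon_1/5$. Distinct segments are $\varepsilon_1$-separated, since the orbits of the $x_i$ stay close during the first $P$ steps. Hence $h_{\rm top}(\tilde g)\ge\frac1T\log J\ge h_*-\eta$. ∎

## 8. Proof of Theorem B

Fix $f\in\mathcal N$ and a small $\delta$, and let $c_0$ be the constant of Proposition 8. Apply Proposition 9 with $\eta=c_0/3$. By (F1), we may take $f_1$ so close to $f$ that $h_{\rm top}(f_1)<h_{\rm top}(f)+c_0/3$.

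Now apply Proposition 8 to $f_1$, with a sufficiently $C^0$-small perturbation. We obtain a smooth $g$, $C\delta$-close to $f$, whose ergodic measures all satisfy
$$\min(h^u,h^s)<h_{\rm top}(f)-2c_0/3<h_{\rm top}(g).\tag{5}$$

By (F2) and (5), an ergodic measure of maximal entropy of $g$ is hyperbolic. By (F4), $h_{\rm top}$ is lower semicontinuous at $g$ in the $C^1$ topology. It follows that there are a neighborhood $\mathcal U$ of $g$ and $c>0$ such that
$$\min\big(h^u(\nu),h^s(\nu)\big)\le h_{\rm top}(g')-2c\tag{6}$$
for all $g'\in\mathcal U$ and all $g'$-invariant $\nu$. Otherwise, (F1) would give a $g$-invariant measure with $h^u=h^s=h_{\rm top}(g)$. Almost all its ergodic components would have the same property, contradicting (5).

The union of such neighborhoods $\mathcal U$ is open and dense. Let $g'\in\mathcal U$ be $C^2$. By (F2), its ergodic measures satisfy $h\le\min(h^u,h^s)+|\lambda^c|$. Together with (6), this proves conclusion 1.

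For conclusion 2 we use [BCS, Theorem 3.1]. It says that $g'$ is strongly positively recurrent if there is $\chi>0$ such that, whenever ergodic measures $\mu_n\to\mu$ satisfy $h(\mu_n)\to h_{\rm top}(g')$:

- $\mu$-almost all points have the same number of positive exponents, and none in $[-\chi,\chi]$;
- the integrated sums of positive exponents of $\mu_n$ converge to that of $\mu$.

Passing to subsequences and inverting if necessary, assume $\lambda^c(\mu_n)\le0$. Then $h^u(\mu_n)=h(\mu_n)$ by (F2). By (F1), almost every ergodic component of $\mu$ has $h^u=h=h_{\rm top}(g')$.

By (6), such a component has $h^s\le h-2c$, and by (F2) it has $\lambda^c\le-2c$. This gives the first condition. The sum of positive exponents is $\lambda^u$ for both $\mu_n$ and $\mu$, and $\lambda^u$ is continuous, which gives the second.

Finiteness and exponential mixing of the measures of maximal entropy now follow from the main theorems of [BCS]. ∎
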